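\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem*{prob*}{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\EL}{\mathbf{EL}}
\newcommand{\se}{\subseteq}
\newcommand{\inv}{^{-1}}

\title[Laws, torsion and universal relations]{Laws, torsion and universal orbit relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
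We prove that no action of a countable group satisfying a law produces a weakly universal countable Borel equivalence relation. This settles the case of the free Burnside groups in a problem of Thomas. The proof is a fixed-point argument for piecewise transformations of an explicit profinite group. In the other direction, cutting and pasting yields a finitely generated periodic group with an orbit relation that is universal modulo null-sets.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This note is about how complicated the orbits of a group can be when the group has no non-abelian free subgroup.

A countable group is called \textbf{action universal} if it has a Borel action whose orbit relation is universal among countable Borel equivalence relations. It is \textbf{weakly action universal} if this holds with countable-to-one homomorphisms in place of reductions; the definitions are recalled in Section~\ref{sec:not}. Groups containing $F_2$ have both properties~\cite{DJK} and amenable groups have neither. Thomas~\cite{Thomas} asked whether action universality characterises the groups containing $F_2$, which is a dynamical form of von Neumann's problem.

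Thomas used cocycle superrigidity to exclude groups with too few subgroups. He then turned to the free Burnside groups $B(2,n)$ of large odd exponent. He proved that they produce relations which are not essentially free, so that this obstruction does not apply, and proposed them as candidates for weak action universality. Later, Marks~\cite{Marks} showed that a subgroup $F_2$ is necessary for \emph{uniform} universality. That is a more restrictive notion, which he conjectured to be equivalent to universality. Our first result involves no uniformity assumption.

\begin{ithm}\label{thm:law}
Every weakly action universal group has a finitely generated subgroup that satisfies no law.
\end{ithm}

\begin{icor}\label{cor:Burnside}
No countable group of finite exponent is weakly action universal. In particular, $B(m,n)$ is not weakly action universal for any $m$ and $n$.
\end{icor}

Theorem~\ref{thm:law} also applies to the finitely presented non-amenable groups of Olshanskii--Sapir~\cite{OS}, which satisfy a law $[x,y]^n=1$. It follows from a more precise statement, in which one measured relation defeats all these groups at once.

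\begin{ithm}\label{thm:explicit}
There is an \textup{(}explicit\textup{)} dense Kazhdan subgroup $\Gamma$ of the profinite group $X=\prod_{m\geq1}\GL_{3m}(\FF_2)$ with the following property.

Suppose that the relation of the translation action of $\Gamma$, restricted to a Borel set of positive Haar measure, weakly reduces to an orbit relation of a countable group $H$. Then some finitely generated subgroup of $H$ satisfies no law.
\end{ithm}

One step of the proof has a parallel in Monod's work on piecewise-projective groups~\cite{Monod13,Monod23}. There, a group without free subgroups is obtained by cutting and pasting the transformations of a much freer group. A map fixed by one of the two groups is also fixed by the other, because the equation expressing this is local. Here the same holds for a space of maps in which a fixed point is supplied by property~(T). The piecewise transformations are certain \emph{right} translations of $X$, and the fixed point allows us to imitate them by elements of $H$ on prescribed finite sets.

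\medskip

One might hope to refine this argument until it produces a free subgroup. Our second result shows that this is impossible, whichever measured relation is used. Write $I_\NN$ for the relation on $\NN$ with a single class.

\begin{ithm}\label{thm:periodic}
There is a finitely generated periodic group $\Lambda$ with the following property.

Let $E$ be any countable Borel equivalence relation on a standard probability space. Then there is a conull $E$-invariant Borel set $X_0$ such that $E|_{X_0}\times I_\NN$ is the orbit relation of a Borel action of $\Lambda$.
\end{ithm}

The measure is not assumed to be invariant or quasi-invariant. If $E$ is compressible, the factor $I_\NN$ can be dropped~\cite[Prop.~2.5]{DJK}. Thus the phenomenon found in~\cite{Monod13} for countable projective groups, whose orbits are those of groups without free subgroups, occurs up to a null-set for every compressible relation.

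\begin{icor}\label{cor:measure}
The shift action of the periodic group $\Lambda$ on $[0,1]^\Lambda$ produces a measure universal relation.
\end{icor}

Hence the measured version of Thomas's question has a negative answer. We do not decide the Borel version for arbitrary groups without free subgroups; what remains of it is discussed in Section~\ref{sec:comments}.

\section{Notation and preliminaries}\label{sec:not}
All relations below are Borel equivalence relations with countable classes on standard Borel spaces. Given relations $E$ on $X$ and $E'$ on $Y$, a \textbf{homomorphism} is a Borel map $f\colon X\to Y$ sending equivalent points to equivalent points. It is a \textbf{reduction} if it also sends inequivalent points to inequivalent points, and a \textbf{weak reduction} if it is countable-to-one. Reductions are weak reductions.

A relation is (weakly) \textbf{universal} if every relation (weakly) reduces to it. It is \textbf{measure universal}~\cite{MSS} if every relation on a standard probability space reduces to it after discarding a null-set.

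A \textbf{law} of a group is a non-trivial word that evaluates trivially on all tuples of elements. Since $F_2$ contains free groups of all finite ranks, it suffices to consider words in two letters.

If a countable group $\Gamma$ acts on $X$, a Borel bijection $\varphi$ of $X$ is \textbf{piecewise-$\Gamma$} if $\varphi(x)\in\Gamma x$ for all $x$. Equivalently, $X$ can be cut into countably many Borel pieces on each of which $\varphi$ is given by an element of $\Gamma$. Such a map preserves every $\Gamma$-invariant measure.

\medskip

We now describe the group of Theorem~\ref{thm:explicit}. Kazhdan groups with a large FC-centre were constructed by Ershov~\cite{Ershov}; the following example is of that kind.

\begin{exam}[A Kazhdan group with many finite normal subgroups]\label{exam:Gamma}
Let $u_m,v_m\in M_m(\FF_2)$ act on the standard basis by $u_me_j=e_{j+1}$ and $v_me_j=e_{j-1}$, where $e_0=e_{m+1}=0$. Let $R$ be the unital subring of $\prod_m M_m(\FF_2)$ generated by $u=(u_m)$ and $v=(v_m)$. Define $\Gamma=\EL_3(R)$, the group generated by the elementary $3\times3$ matrices over $R$. It is a subgroup of
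\[
X=\prod_{m\geq1}Q_m,\qquad\text{where}\quad Q_m=\GL_{3m}(\FF_2).
\]
Ershov and Jaikin-Zapirain~\cite{EJ} proved that $\EL_3$ of any finitely generated unital ring has property~(T). Thus $\Gamma$ is a Kazhdan group.
\end{exam}

\begin{lem}\label{lem:Gamma}
The group $\Gamma$ contains every factor $Q_m$. Consequently it is dense in $X$, and for $\theta\in Q_m$ the right translation $x\mapsto x\theta$ is piecewise-$\Gamma$ for the left translation action of $\Gamma$.
\end{lem}

\begin{proof}
In each factor of the product ring, $1-uv$ is the projection onto the first basis vector and $1-vu$ the projection onto the last. Hence
\[
r=(1-vu)\,u^{m-1}(1-uv)
\]
vanishes in all factors but the $m$th, where it is the matrix unit sending $e_1$ to $e_m$. The elements $v^{m-i}rv^{j-1}$ are then all the matrix units of that factor, so $R$ contains $M_m(\FF_2)$.

It follows that $\Gamma$ contains the elementary matrices of $Q_m$ whose off-diagonal entry lies outside the three diagonal blocks. The remaining elementary matrices are commutators of these, and together they generate $Q_m$. Finally, $x\theta=(x\theta x\inv)x$, and $x\theta x\inv\in Q_m$.
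\end{proof}

\section{Laws and fixed points}
\subsection{Piecewise transformations and spaces of maps}
In this subsection $\Gamma$ is any countable group acting on a standard probability space $(X,\mu)$ and preserving $\mu$. Its orbit relation is $E$.

\begin{exam}[Maps attached to a subrelation]\label{exam:maps}
Let $F\se E$ be a Borel subrelation. For $x\in X$, consider the Hilbert space $\mathcal H_x=\ell^2([x]_E/F)$ on the set of $F$-classes in the orbit of $x$. It depends only on that orbit. Let $\mathcal H$ be the direct integral of these spaces. Its elements are the maps $x\mapsto\xi(x)\in\mathcal H_x$ with $\int\|\xi(x)\|^2d\mu<\infty$ for which $(x,y)\mapsto\xi(x)([y]_F)$ is Borel on $E$, modulo equality almost everywhere.

Every piecewise-$\Gamma$ transformation $\varphi$ acts unitarily on $\mathcal H$ by
\[
(\varphi.\xi)(x)=\xi(\varphi\inv x).
\]
There is a distinguished unit vector $\eta$, for which $\eta(x)$ is the basis vector indexed by $[x]_F$.
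\end{exam}

The equation $\xi(\varphi x)=\xi(x)$ can be checked separately on each piece of $\varphi$. Therefore, just as in~\cite{Monod23}, \emph{a map fixed by $\Gamma$ is fixed by all piecewise-$\Gamma$ transformations}. This leads to the next proposition, a variant of a fact from~\cite{IKT}.

\begin{prop}\label{prop:fixed}
Suppose that $\Gamma$ has property~\textup{(T)} and let $S$ be a finite generating set. There is $0<\delta<1/4$ with the following property.

Let $F\se E$ be a Borel subrelation with $\mu\{x: x\,F\,sx\}\geq1-\delta$ for all $s\in S$. Then for any two piecewise-$\Gamma$ transformations $\varphi,\psi$ we have
\[
\mu\{x: x\,F\,\varphi x\ \text{ and }\ x\,F\,\psi x\}\geq1/4.
\]
\end{prop}

\begin{proof}
By property~(T), we can choose $\delta$ so that, in every unitary representation, a unit vector moved at most $\sqrt{2\delta}$ by each $s\in S$ is within $1/4$ of a fixed vector~\cite[\S1.1]{BHV}. In Example~\ref{exam:maps} we have
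\[
\|s.\eta-\eta\|^2=2\,\mu\{x:(x,sx)\notin F\}\leq2\delta.
\]
Thus there is a $\Gamma$-fixed $\xi$ with $\|\xi-\eta\|\leq1/4$. By Chebyshev's inequality, the set $A=\{x:\|\xi(x)-\eta(x)\|<1/2\}$ has measure at least $3/4$. The set of $x$ for which $x$, $\varphi x$ and $\psi x$ all belong to $A$ therefore has measure at least $1/4$.

For almost every such $x$ we have $\xi(x)=\xi(\varphi x)=\xi(\psi x)$. Hence the basis vectors $\eta(x)$, $\eta(\varphi x)$ and $\eta(\psi x)$ are at mutual distance less than $1$, so they are equal.
\end{proof}

\subsection{Transporting a law}
We return to Example~\ref{exam:Gamma}, with $\mu$ the Haar measure of $X$.

A homomorphism to an orbit relation of $H$ describes each generator of $\Gamma$ piecewise by elements of $H$. This description is almost unchanged under small right translations, as in Ioana's work on profinite actions~\cite{Ioana}. Here we have in addition that small right translations preserve the orbits, and that they generate arbitrarily complicated finite groups.

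\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Let $H$ act on $Y$ and let $f$ be a weak reduction to its orbit relation, defined on a set of positive measure. Since $\Gamma$ is dense, its action is ergodic. We extend $f$ to a conull invariant set by putting $f(x)=f(\gamma x)$, where $\gamma$ is the first element, in some enumeration of $\Gamma$ starting with $1$, that brings $x$ into the original domain. The extension is again a weak reduction. We work on this conull set, which by Lemma~\ref{lem:Gamma} is invariant under right translation by each $Q_m$.

Fix a finite generating set $S$ of $\Gamma$ and take $\delta$ from Proposition~\ref{prop:fixed}. Choose Borel maps $\alpha_s$ to $H$ such that
\[
f(sx)=\alpha_s(x)f(x),\qquad s\in S.
\]
No cocycle identity is required of them. By the Lusin--Novikov theorem, there is also a Borel map $c$ to $\NN$ such that $x\mapsto(f(x),c(x))$ is injective. We collect these data in the map
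\[
\kappa(x)=\big(c(x),(\alpha_s(x))_{s\in S}\big),
\]
which takes countably many values. There is a finitely generated subgroup $H_0<H$ such that the set
\[
U_0=\{x:\alpha_s(x)\in H_0\text{ for all }s\in S\}
\]
has measure at least $1-\delta/2$. We shall prove that $H_0$ satisfies no law.

Let $w=z_\ell\cdots z_1$ be a non-trivial reduced word in two letters. Right translation is continuous on $L^1(X)$, and the subgroups $Q_m$ converge to the identity in $X$. Hence, for all large $m$,
\begin{equation}\label{eq:small}
\mu\{x:\kappa(x\theta)\neq\kappa(x)\}\leq\frac{\delta}{2\ell}\qquad\text{for all }\theta\in Q_m.
\end{equation}
Moreover $F_2$ is residually finite and $Q_m$ contains the symmetric group of degree $3m$. We can thus fix $m$ satisfying~\eqref{eq:small} and $a,b\in Q_m$ with $w(a,b)\neq1$. Put $\theta_0=1$ and $\theta_i=(z_i\cdots z_1)(a,b)$ for $1\leq i\leq\ell$. The set
\[
U=\{x\in U_0:\kappa(x\theta_i)=\kappa(x)\text{ for all }i\}
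\]
has measure at least $1-\delta$.

Define a Borel subrelation $F$ of the $\Gamma$-orbit relation as follows. Two points $x,y$ in the same orbit are $F$-equivalent if there is a \emph{single} $h\in H_0$ with
\[
h\,f(x\theta_i)=f(y\theta_i)\qquad\text{for all }0\leq i\leq\ell.
\]
For $x\in U$ and $s\in S$ we have $x\,F\,sx$, because
\[
f(sx\theta_i)=\alpha_s(x\theta_i)f(x\theta_i)=\alpha_s(x)f(x\theta_i).
\]
We apply Proposition~\ref{prop:fixed} to the right translations by $a$ and $b$. Since $\delta<1/4$, we obtain a point $x\in U$ which is $F$-equivalent to both $xa$ and $xb$. That is, there are $g,h\in H_0$ with
\begin{equation}\label{eq:imitate}
g\,f(x\theta_i)=f(xa\theta_i),\qquad h\,f(x\theta_i)=f(xb\theta_i)\qquad(0\leq i\leq\ell).
\end{equation}

We claim that $z_i(g,h)$ sends $f(x\theta_{i-1})$ to $f(x\theta_i)$. If $z_i$ is the first letter, then $\theta_i=a\theta_{i-1}$ and the claim is~\eqref{eq:imitate} at the index $i-1$. If $z_i$ is the inverse of the first letter, then $\theta_{i-1}=a\theta_i$ and we use~\eqref{eq:imitate} at the index $i$. The second letter is treated in the same way. Composing, we get
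\[
w(g,h)\,f(x)=f(x\theta_\ell).
\]
Now $x\theta_\ell\neq x$ since $\theta_\ell=w(a,b)\neq 1$, whereas $c(x\theta_\ell)=c(x)$ since $x\in U$. By the choice of $c$, this forces $f(x\theta_\ell)\neq f(x)$. Therefore $w(g,h)\neq1$.
\end{proof}

Theorem~\ref{thm:law} and Corollary~\ref{cor:Burnside} follow, since every relation weakly reduces to a weakly universal one.

\section{Cutting and pasting for a periodic group}
We now prove Theorem~\ref{thm:periodic}. We start with a labelled graph generating the given relation and impose torsion on one word at a time. Before a word is made periodic, we cut a small random set of edges so that its powers cannot travel far along the graph. The edges are then pasted back with new labels.

In this section groups act on the right.

\subsection{Labelled graphs}
Let $S$ be a countable set of letters. An \textbf{$S$-graph} on a set $X$ assigns to each $s\in S$ a bijection $x\mapsto xs$ between two subsets of $X$. We view it as a collection of edges labelled $s$. A word $u$ in $S^{\pm1}$ is \textbf{readable} at $x$ if $xu$ is defined; it then traces a path from $x$ to $xu$. A word $v$ \textbf{follows} $u$ at $x$ if both are readable there, $xv=xu$, and the path of $v$ uses only edges of the path of $u$. This relation is transitive.

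Let $G$ be a group generated by $S$. A word is \textbf{geodesic} if no shorter word has the same value in $G$.

\begin{defi}
An $S$-graph is \textbf{$G$-compatible} if $xu=x$ whenever $u$ is readable at $x$ and trivial in $G$.

It is \textbf{$G$-convex} if, whenever $u$ is readable at $x$, every geodesic word with the same value as $u$ follows $u$ at $x$.
\end{defi}

Convexity implies compatibility because the empty word is geodesic. Both properties are preserved when edges are deleted. Compatibility is what is needed for the usual globalisation of partial actions:

\begin{lem}\label{lem:global}
Consider a $G$-compatible Borel $S$-graph on $X$ and a countable group $G'\supseteq G$. There is a standard Borel $G'$-space $Y\supseteq X$ with $Y=XG'$ such that, for $x,y\in X$ and $g\in G'$, we have $xg=y$ if and only if some word with value $g$ leads from $x$ to $y$.
\end{lem}

\begin{proof}
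Declare $(x,g),(y,h)\in X\times G'$ equivalent if some word with value $gh\inv$ leads from $x$ to $y$. This is a Borel equivalence relation, invariant under right multiplication in $G'$. By compatibility, each class contains at most one pair with a given second coordinate. An enumeration of $G'$ thus provides a Borel transversal. Let $Y$ be the quotient, and identify $x$ with the class of $(x,1)$.
\end{proof}

\begin{lem}\label{lem:free}
Let $S\se S'$ and let $G'$ be the free product of $G$ with the free group on $S'\smallsetminus S$. An $S'$-graph is $G'$-convex as soon as its $S$-edges form a $G$-convex graph.
\end{lem}

\begin{proof}
Write a readable word as $u=u_0t_1u_1\cdots t_ru_r$, where the $u_i$ are words in $S^{\pm1}$ and the $t_i$ are new letters or their inverses. If $t_{i+1}=t_i\inv$ and $u_i$ is trivial in $G$, then deleting $t_iu_it_{i+1}$ gives a word that follows $u$, by compatibility. We may therefore assume that this does not occur. By the normal form theorem, a geodesic word with the same value is then $v_0t_1v_1\cdots t_rv_r$, where $v_i$ is geodesic and has the same value as $u_i$. Apply convexity to each $u_i$.
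\end{proof}

\subsection{Adding a relation}
In this subsection and the next, $G$ is a non-elementary hyperbolic group with finite generating set $S$, and $w\in G$ has infinite order. We denote by $d(g,h)=|g\inv h|$ the word metric and by $K_N$ the normal closure of $w^N$.

We use the following consequence of small cancellation theory over hyperbolic groups, see~\cite[\S4 and \S6]{Olshanskii} or~\cite{Delzant}. Its second part is Greendlinger's lemma combined with the stability of quasi-geodesics.

\begin{thm}[Olshanskii, Delzant]\label{thm:sc}
There are integers $m,D_0\geq1$ such that the following holds for all sufficiently large multiples $N$ of $m$.

The group $G/K_N$ is hyperbolic. Moreover, for any geodesic joining two distinct elements of a coset of $K_N$, there is $p\in G$ such that the geodesic passes within $D_0$ of $pw^j$ for all $0\leq j\leq9N/10$.
\end{thm}

Suppose that geodesic triangles in the Cayley graph are $\sigma$-slim. Put $D=D_0+\sigma+1$ and let $B\se G$ be the ball of radius $D$.

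\begin{defi}
An $S$-graph is \textbf{$k$-recurrent} (for $w$) if the following holds. Suppose that $u_0,\ldots,u_k$ are readable at $x$ and that $u_j$ has value $pw^jc_j$, where $p\in G$ and $c_j\in B$. Then there are $i<j$ with $c_i=c_j$ and $xu_i=xu_j$.
\end{defi}

The next proposition is a counterpart for graphs of the way quasi-convex subgroups behave under Dehn filling~\cite{AGM}. It is important that $N$ does not depend on the graph.

\begin{prop}\label{prop:fill}
For every $k$ there is $N\geq1$ such that $G/K_N$ is hyperbolic and every $G$-convex $k$-recurrent $S$-graph is $G/K_N$-convex.
\end{prop}

\begin{proof}
Let $N$ be a large multiple of $m\cdot k!$. Since $G$ is hyperbolic, there are $\tau>0$ and $C$ with $\tau|j|\leq|w^j|\leq\tau|j|+C$ for all $j\in\ZZ$. We assume $\tau N/5>C+4D$.

We first record a shortening property.
\begin{itemize}
\item[$(*)$] If a geodesic from $a$ to $b$ passes within $D$ of both $p$ and $pw^j$, where $3N/5\leq|j|\leq N$, then $d(a,\rho b)<d(a,b)$ for one of the two elements $\rho=pw^{\pm N}p\inv$.
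\end{itemize}
Indeed, exchanging $p$ and $pw^j$ does not change these two elements. We may thus suppose that the geodesic passes near $p$ first, so that
\[
d(a,b)\geq d(a,p)+\tau|j|+d(pw^j,b)-4D.
\]
Choose the sign in $\rho$ opposite to that of $j$. Then $\rho pw^j=pw^{j'}$ with $|j'|=N-|j|$, whence
\[
d(a,\rho b)\leq d(a,p)+\tau(N-|j|)+C+d(pw^j,b).
\]
Comparing the two inequalities gives $(*)$.

Now let $u$ be readable at $x$ and let $v$ be a word which is geodesic in $G/K_N$ and equal to $u$ in that group. Its value $g'\in G$ has minimal length in its coset, and $v$ is also geodesic in $G$. Among the words that follow $u$ at $x$ and have their value $g\in G$ in $K_Ng'$, choose $u'$ minimising $d(g,g')$. By $G$-convexity we can take $u'$ geodesic in $G$. If $g=g'$, then $v$ follows $u'$ by $G$-convexity and we are done.

Suppose that $g\neq g'$ and apply Theorem~\ref{thm:sc} to a geodesic between them. The paths labelled $u'$ and $v$ from the identity complete it to a geodesic triangle. Thus each $pw^j$ with $0\leq j\leq9N/10$ is within $D$ of a vertex of one of these two paths. By $(*)$ and the minimality of $|g'|$, the indices $j$ for which $pw^j$ is within $D$ of the path $v$ lie in an interval of length less than $3N/5$. For $N$ large, there remain $k+1$ consecutive indices for which $pw^j$ is within $D$ of a vertex of the path $u'$.

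By $k$-recurrence, $u'$ has two prefixes $u_i,u_j$ with $xu_i=xu_j$ and with values $pw^ic$ and $pw^jc$, where $0<j-i\leq k$. The word $u_ju_i\inv$ traces a loop at $x$ along the path of $u'$, and its value is $pw^{j-i}p\inv$. Since $j-i$ divides $N$, we can form the two words
\[
(u_ju_i\inv)^{\pm N/(j-i)}\,u'.
\]
They follow $u$ at $x$ and their values are $pw^{\pm N}p\inv g$. By $(*)$, applied to the geodesic from $g'$ to $g$, one of these values is closer to $g'$ than $g$ is. This contradicts the choice of $u'$.
\end{proof}

\subsection{Cutting}
Recurrence can be obtained by deleting edges, and there are many nearly disjoint ways of doing so.

\begin{prop}\label{prop:cut}
Given $n\geq1$, put $M=2^n|B|$ and $k=2M|B|$. For every $G$-convex Borel $S$-graph on $X$, there are Borel sets $X_1,\ldots,X_M\se X$ such that:
\begin{enumerate}[(i)]
\item each point of $X$ belongs to at most $2^{-n}M$ of them;
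\item for each $r$, deleting all edges incident to $X_r$ leaves a $k$-recurrent graph.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y\supseteq X$ be the $G$-space of Lemma~\ref{lem:global}. Let $Y'$ be the set of points whose $\langle w\rangle$-orbit has at least $M$ elements. Join $z\in Y'$ to $zw^j$ for $0<|j|<M$. This Borel graph has bounded degree and hence has a maximal independent set $A$ which is Borel~\cite[\S4]{KST}. The sets $A_r=Aw^r$, for $1\leq r\leq M$, are pairwise disjoint. By maximality, each of them meets any $2M$ consecutive terms of a sequence $(zw^j)_j$ with $z\in Y'$.

Define $X_r=X\cap A_rB$. A point $x$ lies in $X_r$ exactly when $xB\inv$ meets $A_r$. This happens for at most $|B|$ indices $r$, which proves~(i).

For~(ii), let $u_0,\ldots,u_k$ be readable at $x$ in the cut graph, with values $pw^jc_j$. Put $z_j=xpw^j\in Y$, so that $xu_j=z_jc_j$. Suppose that some $z_j$ lies in $A_r$. Then $xu_j\in X_r$ has no incident edge, so neither has $x$ and all the words $u_i$ are empty. The elements $c_i=w^{-i}p\inv$ of $B$ are then pairwise distinct, which is impossible since $k\geq|B|$.

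Thus all $z_j$ avoid $A_r$, and therefore their common $\langle w\rangle$-orbit has fewer than $M$ elements. The pairs $(z_j,c_j)$ take fewer than $M|B|\leq k$ values, so two of them coincide.
\end{proof}

\subsection{Pasting}
We construct the group first, without reference to any equivalence relation.

Let $S_0$ consist of two letters. The alphabet $S_n$ is obtained from $S_{n-1}$ by adding a new copy $s^{(n)}$ of each $s\in S_{n-1}$ and one further letter $t_n$. Put $S=\bigcup_nS_n$. List all words in $S^{\pm1}$ as $w_1,w_2,\ldots$, allowing repetitions, in such a way that $w_n$ only involves $S_{n-1}$.

Let $G_0$ be free on $S_0$. Suppose that $G_{n-1}$ is a non-elementary hyperbolic group generated by $S_{n-1}$.
\begin{itemize}
\item If $w_n$ has infinite order in $G_{n-1}$, take $M_n$ and $k_n$ from Proposition~\ref{prop:cut} with parameter $n$. Let $\overline G_{n-1}$ be the quotient of $G_{n-1}$ given by Proposition~\ref{prop:fill} for $w_n$ and $k_n$.
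\item Otherwise put $M_n=1$ and $\overline G_{n-1}=G_{n-1}$.
\end{itemize}
Define $G_n$ as the free product of $\overline G_{n-1}$ with the free group on $S_n\smallsetminus S_{n-1}$. It is again non-elementary hyperbolic. The direct limit $G$ of the groups $G_n$ is generated by $S$ and is periodic.

Every countable periodic group embeds in a finitely generated periodic group~\cite{Hickin,Phillips}. Applying this to $G\times\bigoplus_\NN\ZZ/2\ZZ$, we obtain a finitely generated periodic group $\Lambda$ containing $G$ with infinite index.

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Let $E$ be a relation on $(X,\mu)$. By the Feldman--Moore theorem~\cite{FM}, it is generated by Borel bijections $\varphi_1,\varphi_2,\ldots$ of $X$. Endow $\Omega=\prod_n\{1,\ldots,M_n\}$ with the product of the uniform measures. For $\omega\in\Omega$ we define inductively a $G_n$-convex Borel $S_n$-graph $\mathcal G_n$ on $X$, depending only on $\omega_1,\ldots,\omega_n$.

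The graph $\mathcal G_0$ has no edges. Given $\mathcal G_{n-1}$, choose sets $X_1,\ldots,X_{M_n}$ as in Proposition~\ref{prop:cut} for $w_n$; if $w_n$ has finite order in $G_{n-1}$, let $X_1=\varnothing$. On every edge incident to $X_{\omega_n}$, change the label $s$ to $s^{(n)}$. Then add an edge labelled $t_n$ from each $x$ to $\varphi_n(x)$. The result is an $S_n$-graph $\mathcal G_n$.

The $S_{n-1}$-edges of $\mathcal G_n$ form the cut graph, which is $\overline G_{n-1}$-convex by Propositions~\ref{prop:fill} and~\ref{prop:cut}. By Lemma~\ref{lem:free}, $\mathcal G_n$ is $G_n$-convex.

Any given edge is relabelled at step $n$ with probability at most $2\cdot2^{-n}$. By the Borel--Cantelli lemma, its label almost surely stabilises. Let $W$ be the Borel set of pairs $(x,\omega)$ for which the labels of all edges in the $E$-class of $x$ stabilise. There are countably many such edges, so
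\begin{equation}\label{eq:all}
\text{for every $x\in X$, we have $(x,\omega)\in W$ for almost every $\omega$.}
\end{equation}
By Fubini's theorem we can fix $\omega$ such that the $E$-invariant Borel set $X_0=\{x:(x,\omega)\in W\}$ is conull.

The final labels define a Borel labelled graph on $X_0$ whose connected components are the $E$-classes. Any finite collection of its edges appears, with the same labels, in $\mathcal G_n$ for all large $n$. It is therefore an $S$-graph. It is also $G$-compatible, since a word trivial in $G$ is trivial in $G_n$ for all large $n$. Lemma~\ref{lem:global} now provides a Borel $\Lambda$-space $Y=X_0\Lambda$ whose orbit relation restricts to $E$ on $X_0$.

It remains to identify $Y$ with $X_0\times\NN$. Choose a Borel map $\pi_0\colon X_0G\to X_0$ which is the identity on $X_0$ and moves each point within its orbit. The space $Y$ is the disjoint union of the sets $X_0G\lambda$, where $\lambda$ runs over representatives of the infinitely many cosets $G\lambda$. Setting $\pi(y\lambda)=\pi_0(y)$ gives a Borel map $\pi\colon Y\to X_0$ with countably infinite fibres. Two points are in the same $\Lambda$-orbit exactly when their images under $\pi$ are $E$-equivalent. A Borel enumeration of the fibres, given by the Lusin--Novikov theorem, completes the proof.
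\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
The relation $E|_{X_0}$ reduces to the orbit relation on $Y$. If $\iota\colon Y\to[0,1]$ is a Borel injection, then $y\mapsto(\iota(y\lambda))_{\lambda\in\Lambda}$ embeds $Y$ equivariantly into the shift.
\end{proof}

\section{Additional comments}\label{sec:comments}
\subsection{Between laws and free subgroups}
Theorems~\ref{thm:explicit} and~\ref{thm:periodic} fit together as follows. In the first proof, the elements $g,h$ imitate two given transformations along one finite path, but they depend on that path. This excludes any law. It is compatible with each individual element having finite order, and the second proof realises that possibility. In particular, the group $\Lambda$ necessarily has infinite exponent.

Another way to state the conclusion of Theorem~\ref{thm:law} is that an ultrapower of a weakly action universal group contains $F_2$. By Theorem~\ref{thm:periodic}, one cannot remove the ultrapower by exhibiting a single measured relation that fails to reduce.

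\subsection{The remaining cases}
The measure $\mu$ was used only at one point in the proof of Theorem~\ref{thm:periodic}, namely to choose $\omega$. By~\eqref{eq:all}, a random $\omega$ is suitable for any prescribed orbit, but we do not know how to make one Borel choice that serves all orbits. This difficulty is close to the question of Slaman and Steel studied in~\cite{DayMarks}. If Marks's conjecture is true, then $\Lambda$ is not action universal.

Theorem~\ref{thm:law} says nothing about the piecewise-projective groups of~\cite{Monod13}, since they satisfy no law. The same is true of Thompson's group $F$, whose non-amenability was recently announced by OpenAI; see~\cite{KimLodha}.

\begin{prob*}
Is Thompson's group $F$, or any countable group of piecewise-projective homeomorphisms of the line, weakly action universal?
\end{prob*}

Finally, the actions obtained in Theorem~\ref{thm:periodic} preserve no probability measure.

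\begin{prob*}
Is every probability measure preserving relation, up to a null-set, the orbit relation of a periodic group?
\end{prob*}

\end{document}
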